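# Groups acting geometrically on CAT(0) Coxeter cell complexes are biautomatic

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every group acting properly and cocompactly on a CAT(0) Coxeter cell complex is biautomatic. We also prove the Parallel Wall Theorem for all CAT(0) Coxeter cell complexes, and show that in the cocompact case the dual cube complex is finite dimensional and uniformly locally finite.

## 1. Introduction

A *Coxeter cell* is the convex hull of the orbit, under a finite reflection group, of a point at distance ½ from each wall of a Weyl chamber. A *CAT(0) Coxeter cell complex* is a CAT(0) Euclidean polyhedral complex whose cells are Coxeter cells of finitely many shapes. The mirrors of the cells fit together into *walls* [HP, K2]. Examples include finite-dimensional CAT(0) cube complexes and Davis complexes. A *geometric action* is a proper cocompact action by cellular isometries.

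### Previous results

CAT(0) groups need not be biautomatic [LM], and it is a long-standing problem to decide which polyhedral geometries force biautomaticity [FHT]. Niblo and Reeves proved it for cube complexes [NR1, Sw], and Osajda and Przytycki for Coxeter groups [OP]. For Coxeter cell complexes the best result is that of Kristof-Tessier and Przytycki [KP, Cor. 2.15]. It assumes that the complex is *bipodal* and that families of pairwise crossing walls have bounded size. Bipodality can fail even in dimension two [K2, §5].

The Parallel Wall Theorem says that a vertex far from a wall is separated from it by another wall. It was known for Davis complexes [BrH], in dimension two ([K1]; see [JW, HW] for the cocompact case), and under the two assumptions above [K2]. The general case is stated as open in [K2]. Finite dimensionality of the dual cube complex was known for Coxeter groups [NR2], their blowups [KP], and cocompact 2-complexes [JW].

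### Results

Let $X$ be any CAT(0) Coxeter cell complex.

**Theorem A.** *Every group acting geometrically on $X$ is biautomatic.*

**Theorem B.** *There is $C$, depending only on the shapes of the cells, such that each point $x\in X$ is separated from each wall $W$ by at least $d(x,W)/C-C$ walls.*

Theorem B needs neither a group action nor local finiteness. By [K2, Cor. 3.5], it implies that the dual cube complex of every locally finite $X$ is locally finite.

**Theorem C.** *If $G$ acts geometrically on $X$, the dual cube complex has bounded valence, hence finite dimension. The proper action of $G$ on it is cocompact if and only if $X$ contains no Coxeter flat.*

A Coxeter flat, defined in §4, is a flat of dimension at least two on which the walls form an irreducible affine reflection arrangement. For Coxeter groups the cocompactness criterion is due to Caprace and Mühlherr [CM]. By Theorem C and [SW], every subgroup of $G$ is virtually abelian or contains a nonabelian free group.

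### Method

We show that many walls crossing both $W$ and a perpendicular to $W$ force a flat triangle, and that the pencil of walls at its apex contains a wall disjoint from $W$. This proves Theorem B. Under cocompactness, large triangles of this kind produce Coxeter flats, and these are the only reason that a vertex of the dual cube complex can be far from $X$. We then slow down the normal cube paths of [NR1] inside Coxeter flats, by a local rule whose delays do not accumulate.

Lemma 2.1 and the triangle inequality in Corollary 2.2 are from [K2, §4]. For Coxeter groups, nested triangles and flats were studied by Caprace [Ca] and Caprace–Haglund [CH]. Our use of affine functions is inspired by [LS], and §7 follows the viewpoint of [Sw].

## 2. Walls and angles

The letter $C$ denotes constants that may change from line to line. In §§2–3 they depend only on the shapes of cells. We write $\pi_Q$ for the projection to a closed convex set $Q$.

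We use the following facts [K2, Prop. 2.11, Cor. 2.12]. A wall $V$ is closed and convex, and its complement consists of two convex open halfspaces $V^\pm$. Its open ½-neighbourhood $N(V)$ is convex and isometric to $V\times(-\frac12,\frac12)$. The edge-path distance between vertices is the number of walls separating them.

Here *separating* two sets always means having them in different open halfspaces. Since $X$ is quasi-isometric to its 1-skeleton [BH, I.7.31] and each cell meets boundedly many walls,
$$d(a,b)/C-C\le\#\{\text{walls separating }a\text{ from }b\}\le Cd(a,b)+C.\tag{1}$$

Let $f_V$ be the signed distance to a cooriented wall $V$. It is affine along geodesics in $N(V)$, and $|f_V|$ is convex. On a geodesic issuing from $V$, the sign of $f_V$ is the sign of its initial slope, zero included.

**Local structure.** Near an interior point $z$ of a cell $Z$, the space $X$ is the product of $T_zZ$ with a cone. A reflection of a larger cell that fixes $z$ restricts to a reflection of $Z$. So for each wall $V\ni z$, the function $f_V$ is locally the linear function given by a unit normal $n_V\in T_zZ$.

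Distinct walls *cross* if they meet. Then $\langle U,V\rangle:=n_U\cdot n_V$ is constant along $U\cap V$, and the sector $U^+\cap V^+$ has angle $\arccos(-\langle U,V\rangle)$. Only finitely many angles occur.

The walls containing $U\cap V$ form the *pencil* of $U$ and $V$. It consists of boundedly many walls, say $m$, which divide $X$ as $m$ equally spaced concurrent lines divide the plane. In particular it contains the reflection $r_UV$.

**Flat sets.** Let $F\subset X$ be isometric to a closed convex subset of $\mathbb R^d$ with nonempty interior. If $V$ meets $F$, then $f_V$ has a constant gradient $\nabla V$ on $F\cap N(V)$. Either $\nabla V=0$ and $F\subset V$, or $V$ *cuts* $F$ in a hyperplane section, called its *trace*. Call $V$ *normal* to $F$ if $|\nabla V|=1$.

At a point $z\in F$, the gradient $\nabla V$ is the image of $n_V$ under a linear map of norm at most one, the adjoint of the local projection $F\to T_zZ$. Hence, if $U$ and $V$ meet in $F$ and $V$ is normal, then $\langle U,V\rangle=\nabla U\cdot\nabla V$. If both are normal, so is their whole pencil.

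**Minimizers.** We will minimize the perimeter of polygons whose vertices are either fixed or constrained to intersections of walls. Minimizers exist. Indeed, polygons of bounded length lie in unions of boundedly many cells [BH, I.7.28–30]. Such unions are compact and, with the constraints marked, have finitely many isomorphism types.

**Lemma 2.1.** *Let $U,V$ cross, let $a\in U\setminus V$ and $b\in V\setminus U$, and let $z\in U\cap V$ minimize $d(a,z)+d(z,b)$. Let $\beta$ be the angle between the half of $U$ containing $a$ and the half of $V$ containing $b$. Then $\angle_z(a,b)\ge\beta$, with equality only if both segments start in the plane spanned by $n_U,n_V$. The same holds inside an intersection $Y$ of walls, if $n_U,n_V$ have independent projections to $Y$ and angles are measured in $Y$.*

*Proof.* The tangent cone at $z$ is $\mathbb R^2\times T_z(U\cap V)$. Let $\xi,\eta$ be the second components of the unit directions to $a,b$. First variation in the directions $\xi$ and $\eta$ gives $|\xi|^2,|\eta|^2\le-\langle\xi,\eta\rangle$. Thus $|\xi|=|\eta|=t$ and $\langle\xi,\eta\rangle=-t^2$. Therefore $\cos\angle_z(a,b)=(1-t^2)\cos\beta-t^2$. The proof in $Y$ is identical. ∎

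A *wall triangle* consists of three pairwise crossing walls with no common point. A *wall quadrilateral* consists of four cyclically crossing walls, with opposite ones disjoint. Their angles are those of the inner sectors.

**Corollary 2.2.**

(a) *A wall triangle has angle sum at most $\pi$, also inside $Y$ as above. If equality holds in $X$, its walls bound a flat triangle to which they are normal.*

(b) *A wall quadrilateral has angle sum at most $2\pi$.*

(c) *Two walls are disjoint if they cross a third in disjoint sets and the interior angles on one side of the third sum to $\pi$.*

(d) *Suppose $V$ crosses $W$, $p\in V$, and $o=\pi_W(p)\notin V$. Then the half of $V$ containing $p$ and the half of $W$ containing $o$ form an acute angle.*

(e) *If $V$ crosses $W$ and $o\in W$, then $d(o,V\cap W)\le Cd(o,V)$.*

*Proof.* For (a) and (b), choose a point in each corner so as to minimize the perimeter. Apply Lemma 2.1 and the angle-sum inequalities, with their equality cases [BH, II.2.9, II.2.11]. Part (c) follows from (a).

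For (d), apply Lemma 2.1 to $p,o$. The resulting triangle has a right angle at $o$, so its angle at $z$ is acute. For (e), we may assume $\pi_V(o)\notin W$. Apply the lemma to $o,\pi_V(o)$ and use the comparison triangle. ∎

**Lemma 2.3.** *Let a closed convex set $Q$ meet a wall $V$. Suppose that at each point of $Q\cap V$, both directions $\pm n_V$ point into $Q$. Then $\pi_Q$ preserves each of $V$, $V^+$ and $V^-$.*

*Proof.* Let $y\in V$ and $z=\pi_{Q\cap V}(y)$. By convexity and the hypothesis, the component tangent to $V$ of any direction into $Q$ at $z$ points into $Q\cap V$. So no direction into $Q$ makes an acute angle with $[z,y]$, and $z=\pi_Q(y)$.

Conversely, if $\pi_Q(y)\in V$, then $[\pi_Q(y),y]$ is perpendicular to $n_V$, so $y\in V$. Finally, $\pi_Q$ is constant on $[y,\pi_Q(y)]$, so this segment misses $V$ when $y\notin V$. ∎

**Lemma 2.4.** *A family of pairwise crossing walls, all separating a point $a$ from a point $b$, has at most $C$ members.*

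*Proof.* Coorient the walls $V_i$ towards $b$. By Ramsey's theorem, we may assume $\langle V_i,V_j\rangle=c$ for all $i\ne j$. It suffices to find a common point.

Suppose $c\le0$. Put $Q=\bigcap\overline{V_i^-}$ and $z=\pi_Q(b)$. Assume $z\notin V_i$, and let $o=\pi_{V_i}(z)$. If $o\in V_j^+$, then $V_j$ meets $[z,o)$, and Corollary 2.2(d) makes the sector $V_i^-\cap V_j^+$ acute. This contradicts $c\le0$. So $o\in Q$, and $\angle_z(b,o)\ge\pi/2$. The triangle with vertices $z$, $o$ and $[z,b]\cap V_i$ now has two non-acute angles, which is impossible. Thus $z$ lies on every $V_i$.

Suppose $c>0$ and, inductively, that any $k-1$ of the walls meet, where $k\ge3$. Put $Y=V_4\cap\dots\cap V_k$. The normalized projections to $Y$ of the normals of $V_1,V_2,V_3$ have pairwise inner products $c/(1+(k-3)c)>0$. If these walls formed a triangle in $Y$, its angles would be all obtuse, or of the form $\beta,\beta,\pi-\beta$. Both contradict Corollary 2.2(a). So any $k$ of the walls meet. ∎

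## 3. The Parallel Wall Theorem

**Proposition 3.1.** *There is $C$ with the following property. Let $k\ge2$, $x\notin W$ and $o=\pi_W(x)$. Let $\mathcal V$ be a set of at least $Ck$ walls that cross $W$ and separate $x$ from $o$. Then there are $V_1,\dots,V_k\in\mathcal V$, and cooriented walls $A_i,B_i$ in the pencil of $V_i$ and $W$, such that:*

1. *the $A_i$ are pairwise disjoint, and $[o,x]$ crosses them in order;*
2. *$B_i$ crosses $A_j$ for $i<j$, and the numbers $\langle A_j,W\rangle$ and $\langle A_j,B_i\rangle$ do not depend on the indices;*
3. *$W,B_1,A_k$ bound a flat triangle to which they are normal;*
4. *for $i<k$, the pencil of $B_i$ and $A_k$ contains a wall $W_i$ separating $x$ from $W$, and the $W_i$ are distinct.*

*Proof.* Fix $V\in\mathcal V$. On the side of $W$ containing $x$, the other walls of the pencil of $V$ and $W$ make angles $j\pi/m$, $0<j<m$, with the half of $W$ containing $o$. Among those separating $x$ from $o$, let $A$ have the largest angle, say $\beta$. By Corollary 2.2(d), $\beta<\pi/2$. So the next wall $B$, of angle $\beta+\pi/m$, is not $W$. Coorient $A$ and $B$ away from $o$. Then $x\notin B^+$.

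Pencils have bounded size, and $(m,\beta)$ takes finitely many values. By Lemma 2.4 and Dilworth's theorem, a definite proportion of the walls in $\mathcal V$ give pairs $(A_i,B_i)$ with the same $(m,\beta)$ and with the $A_i$ pairwise disjoint. Order them along $[o,x]$, and put
$$L_i=A_i\cap W,\qquad p_i=A_i\cap[o,x].$$
The $B_i$ are pairwise disjoint by Corollary 2.2(c).

For $i<j$ we have $p_j\in B_i^-$ and $L_j\subset B_i^+$. Thus $B_i$ crosses $A_j$, and $W,B_i,A_j$ form a wall triangle. Its angles on $W$ are $\beta$ and $\pi-\beta-\pi/m$. Its third angle $\varphi_{ij}$ is that of the sector $B_i^+\cap A_j^-$. Hence
$$\delta_{ij}:=\pi/m-\varphi_{ij}\ge0.$$

For $i<j<l$, the wall quadrilateral $A_j,B_j,A_l,B_i$ has angles
$$\pi/m,\qquad\pi-\varphi_{jl},\qquad\varphi_{il},\qquad\pi-\varphi_{ij}.$$
Their sum is at most $2\pi$, so
$$\delta_{ij}+\delta_{jl}\le\delta_{il}.$$
The $\delta_{ij}$ lie in a fixed finite subset of $[0,\pi]$. If we divide the indices into a sufficiently large fixed number of consecutive blocks, then $\delta$ must vanish identically on one block. For suitable $C$, each block has at least $k$ elements. Keep $k$ indices from this block and renumber. Now (1)–(3) hold.

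Since $\varphi_{ik}=\pi/m$, the pencil of $B_i$ and $A_k$ contains walls at every multiple of $\pi/m$ from $A_k$. The angle between $W$ and $A_k$ is such a multiple. By Corollary 2.2(c), the pencil therefore contains a wall $W_i$ disjoint from $W$.

We have $W_i\cap A_k=B_i\cap A_k$. So the $W_i$ are distinct, and each separates $p_k$ from $L_k$, hence from $W$. Since $p_k\in[o,x]$, each separates $x$ from $W$. ∎

*Proof of Theorem B.* By (1), at least $d(x,W)/C-C$ walls separate $x$ from $\pi_W(x)$. Those that miss $W$ separate $x$ from $W$. If more than half of them cross $W$, apply Proposition 3.1. ∎

## 4. Coxeter flats

From now on $G$ acts geometrically on $X$, and constants may depend on $X$. Balls of a given radius meet boundedly many walls.

A *flat* is a subset isometric to $\mathbb R^d$. The union $P(F)$ of the flats parallel to $F$ is closed and convex, and splits as a product $F\times Y$.

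**Definition.** A *Coxeter flat* is a flat $E$ of dimension at least two such that all walls cutting $E$ are normal to it, and their traces form the reflection arrangement of an irreducible affine Weyl group. We call them the *walls of $E$*. Walls of $E$ with parallel traces form a *family*.

**Lemma 4.1.** *If $U$ cuts a flat $F$, there is an affine function $\phi_U$ on $P(F)$ that has zero set $U\cap P(F)$ and equals $f_U$ on $N(U)\cap P(F)$. In particular, $U$ cuts all flats parallel to $F$, with the same gradient.*

*Proof.* Replace $F$ by a line in $F$ cut by $U$, so that $P(F)=\mathbb R\times Y$. On $F$, and hence on each parallel line, $f_U$ tends to opposite infinities at the two ends. So $U\cap P(F)$ is the graph of a function $\psi:Y\to\mathbb R$. The graph is convex, so $\psi$ is affine. On each strip $\mathbb R\times[y,y']$, within $N(U)$, the affine function $f_U$ is a constant multiple of $t-\psi$. The multiple is therefore independent of $y$. ∎

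**Lemma 4.2.** *Suppose three walls are normal to a flat plane $F$ and their traces bound a triangle. Then $F$ lies in a Coxeter flat.*

*Proof.* Call a flat *good* if the gradients of its normal walls span it and cannot be split into two nonempty mutually orthogonal sets. The plane $F$ is good. Let $E\supset F$ be good of maximal dimension.

Suppose $S$ cuts $E$ and $t=\sqrt{1-|\nabla S|^2}>0$. By goodness, some normal wall $U$ has gradient neither parallel nor orthogonal to $\nabla S$. Then $\langle U,S\rangle\ne0$. Choose a line $\ell\subset E\cap S$ cut by $U$, at a point $z$. The wall $U'=r_SU$ also cuts $\ell$. The affine function
$$\phi=\frac{\phi_U-\phi_{U'}}{2\langle U,S\rangle}$$
on $P(\ell)$ equals $f_S$ near $z$, and hence on the convex set $P(\ell)\cap N(S)$.

Let $\gamma(a)$, $|a|<\frac12$, be the segment through $z$ in direction $n_S$. It lies in $P(\ell)$. For $e\in E$, the slope of $\phi$ along $[\gamma(a),e]$ is the cosine of the angle between this segment and $\gamma$. By first variation, $d(\gamma(a),e)^2$ has derivative $-2(\phi(e)-a)$. Since $\phi(e)=\nabla S\cdot(e-z)$, integration gives
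$$d(\gamma(a),e)^2=|e-z-a\nabla S|^2+a^2t^2.$$
By the flat triangle lemma [BH, II.2.9–10], the geodesic cone over $E$ with apex $\gamma(a)$ is Euclidean. Its closure is a slab, so $\gamma(a)\in P(E)$.

The same argument applies to every flat parallel to $E$. Write $P(E)=E\times Y$ and $\phi_S(e,y)=\nabla S\cdot e+\psi(y)$. Since $f_S$ is 1-Lipschitz, the affine function $\psi$ is $t$-Lipschitz. Taking $a=\pm\frac14$ above shows that from every $y$ there are segments of length $t/4$ on which $\psi$ has slopes $t$ and $-t$. Concatenating them gives a geodesic line $\ell'\subset Y$ on which $\psi$ has slope $t$. Then $E\times\ell'$ is a larger good flat, because $S$ and all walls normal to $E$ are normal to it. This contradiction shows that every wall cutting $E$ is normal.

The traces form a locally finite arrangement. By the existence of pencils, it contains $r_UV$ whenever the traces $U,V$ are not parallel. If they are parallel, choose a trace $T$ neither parallel nor perpendicular to them, and use $r_UV=r_{r_UT}(r_Ur_TV)$. So the arrangement is invariant under its reflections. It is essential and irreducible and has no common point. Hence it is the arrangement of an irreducible affine Weyl group [AB, §10.1]. ∎

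Let $E$ be a Coxeter flat. A wall meeting $P(E)$ either is a wall of $E$, or contains a flat parallel to $E$ and so crosses every wall of $E$. In both cases Lemma 2.3 applies to that wall with $Q=P(E)$. Walls missing $P(E)$ are called *remote*.

Lemma 2.3 also shows that the walls of $E$, and their halfspaces, are preimages under $\pi_E$. So two walls in one family are disjoint. Two walls in different families cross, and their pencil consists of walls of $E$. The number of families is bounded. By (1), the spacing in each family is bounded above and below.

**Proposition 4.3.** *There is $C$ with the following property. Suppose $S$ crosses $W$, $p\in S$, and $D=d(\pi_W(p),S)\ge C$. Then $W$ is a wall of a Coxeter flat $E$, and at least $D/C$ walls of $E$ separate $p$ from $W$.*

*Proof.* Put $o=\pi_W(p)$. Each wall separating $o$ from $S$ crosses $W$ and separates $o$ from $p$. By Theorem B, we may apply Proposition 3.1 to these walls with $k\ge D/C$. Let $\Delta$ be the resulting flat triangle.

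The side of $\Delta$ in $W$ is a common perpendicular of $L_1$ and $L_k$. Both sets meet every segment from $o$ to $S\cap W$. By Corollary 2.2(e) and the finiteness of the set of angles, $\operatorname{diam}\Delta\le CD$. The walls $A_2,\dots,A_{k-1}$ cross the sides of $\Delta$ in $W$ and $B_1$. So the inradius of $\Delta$ tends to infinity with $D$, by (1). By Proposition 3.1(2), all these walls have the same gradient as $A_k$.

The walls normal to $\Delta$ cut it into convex tiles. Traces through a point are equally spaced, so each tile angle is an integer submultiple of $\pi$. A tile at an acute corner of $\Delta$ is therefore a triangle. Adjacent tiles have equal angles at the ends of their common side, so a tile adjacent to a triangular tile is its mirror image. Thus all tiles are congruent triangles. Two of the parallel traces of the $A_j$ are at bounded distance, so the tiles have bounded diameter.

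We claim that, for large $D$, the three walls of a tile containing the incentre are walls of a common Coxeter flat. Otherwise take counterexamples with $D\to\infty$. After translating by $G$ and passing to a subsequence, the three walls are fixed, and the triangles $\Delta$ converge to a flat plane to which these walls are normal. Their traces are pairwise nonparallel. They are not concurrent, since three walls with a common point and singular Gram matrix lie in one pencil. Lemma 4.2 gives a contradiction.

The walls of a tile lie in pencils of the walls of any adjacent tile. So $W$ and $A_2,\dots,A_k$ are walls of this Coxeter flat, and so is $B_1$. Taking pencils again, so are all the $B_i$ and all the $W_i$. ∎

**Proposition 4.4.**

(a) *Coxeter flats with two disjoint walls in common are parallel. Consequently, a ball of given radius meets boundedly many sets $P(E)$.*

(b) *Let $S$ be remote for $E$, and let $H$ be its closed halfspace disjoint from $P(E)$. Then $\operatorname{diam}\pi_E(H)\le C$.*

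*Proof.* Let $W\ne W'$ belong to one family of $E$, cooriented alike. Suppose a wall $S$ crosses both, with
$$\langle S,W\rangle=\langle S,W'\rangle=c.\tag{2}$$
Assume $S\cap E=\emptyset$. Take any segment $[e,e']\subset E$ running perpendicularly from $W$ to $W'$. Choose $z\in S\cap W$ and $z'\in S\cap W'$ minimizing the perimeter of $e,z,z',e'$. The angles at $e,e'$ are right angles. By Lemma 2.1 and (2), the other two sum to at least $\pi$. So the quadrilateral bounds a flat trapezoid [BH, II.2.11], to which $S,W,W'$ are normal.

*Step 1: if $c\ne0$, then $S$ is a wall of $E$.* Otherwise $S$ misses $E$, and the trapezoid has an oblique top. Reflect $S$ in the vertical wall at the obtuse corner. The new trace descends across the trapezoid. Keep reflecting alternately in $W$ and $W'$ until a trace meets the base. That wall cuts $E$. Reversing the reflections shows that $S$ is a wall of $E$, a contradiction.

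*Step 2: proof of (a).* Suppose two walls in one family of $E'$ are walls of $E$. By Step 1, so are all walls in every other family of $E'$ not perpendicular to the first. By irreducibility and symmetry, $E$ and $E'$ have the same walls.

A wall separating $e\in E'$ from $\pi_E(e)$ then cuts neither flat, so it separates $E'$ from $E$. There are finitely many such walls. By (1) and symmetry, the flats are at finite Hausdorff distance, hence parallel. For the last assertion, note that each point of a Coxeter flat is uniformly close to two walls in one family.

*Step 3: no remote wall satisfies (2).* Suppose $S$ does. Then $c=0$. By (a) and cocompactness, $d(S,P(E))$ is attained. Replacing $E$ by a parallel flat, we may assume that $d(\cdot,S)$ has a nonempty minimum set $M\subset E$. This set is closed and convex.

All the trapezoids are now rectangles. So $d(\cdot,S)$ is constant on each $[e,e']$, and by convexity this is its minimum on the line through $e,e'$. Thus $M$ meets $W$, and $e\in M\cap W$ implies $[e,e']\subset M$.

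Let $T$ be a wall of $E$ through a point $q\in M$. The point $q'=\pi_S(q)$ projects back to $q$, so $[q,q']\subset T$. Hence $\langle S,T\rangle=0$. Translating $[q,q']$ in the product $N(T)$ shows that
$$q\pm\varepsilon n_T\in M\quad\text{for small }\varepsilon.\tag{3}$$

Suppose a linear functional attains its maximum over $M$ at $e\in M\cap W$. By (3) it kills $n_W$, so it is maximal along all of $[e,e']$. It then kills $n_T$ for every wall $T$ of $E$ meeting $[e,e']$.

These normals span $E$. Indeed, a slight extension and generic perturbation of $[e,e']$ gives a gallery crossing $W$, $W'$, and only walls that meet $[e,e']$. The reflections in its walls generate an infinite parabolic subgroup, which must be the whole irreducible affine group.

So the functional is zero, and $e$ is an interior point of $M$. By connectedness, $M$ contains the hyperplane $W\cap E$. Any boundary of $M$ then consists of parallel hyperplanes, contradicting (3) for an oblique $T$. Thus $M=E$. By the sandwich lemma [BH, II.2.12], $S$ contains a flat parallel to $E$, so it is not remote.

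*Step 4: proof of (b).* By Step 3 and the finiteness of the set of angles, a remote wall $S$ crosses boundedly many walls of $E$. It crosses every wall separating two points of $\pi_E(S)=\pi_E(H)$. Now use (1). ∎

From now on we do not distinguish between parallel Coxeter flats when counting or indexing them.

## 5. The dual cube complex

The vertex set $\mathcal C$ of the dual cube complex [HW] consists of choices $\sigma$ of one open halfspace $\sigma(V)$ for each wall. The chosen halfspaces must pairwise intersect, and all but finitely many must contain any given vertex. Thus $X^{(0)}\subset\mathcal C$. A wall separates two elements of $\mathcal C$ if they differ on it, and their distance is the number of such walls.

A wall $U$ *separates $\sigma$ from a set $Q\subset X$* if $Q$ lies in the open halfspace opposite to $\sigma(U)$. If $U$ separates $\sigma$ from a wall $V$, then $\sigma(U)\subset\sigma(V)$. Call $V$ *adjacent* to $\sigma$ if no wall separates them. Adjacent walls correspond to the edges of the cube complex at $\sigma$. We reserve the word *incident* for walls dual to edges of $X$ at a vertex of $X$.

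For a Coxeter flat $E$, choose an origin and a reduced irreducible root system $\Phi$ of linear forms so that the traces are $\{\alpha=j\}$, with $\alpha\in\Phi$ and $j\in\mathbb Z$. The norm $\|v\|=\max_\alpha|\alpha(v)|$ is uniformly comparable to the Euclidean norm.

Define the *counters* $k_\alpha(\sigma)\in\mathbb Z+\frac12$ by requiring that $\sigma$ choose the side $\{\alpha>j\}$ exactly when $k_\alpha(\sigma)>j$. For a vertex $y$, put $y_E=\pi_E(y)$. Then $|k_\alpha(y)-\alpha(y_E)|<\frac12$. Define
$$\operatorname{def}_E(\sigma)=\min_{z\in E}\max_{\alpha\in\Phi}|k_\alpha(\sigma)-\alpha(z)|.$$

**Lemma 5.1.** *If $y$ is a vertex and $d(y,z)\ge C$, then some wall $S$ incident to $y$ separates $y$ from $z$ and satisfies $d(z,S)\ge d(y,z)/C$.*

*Proof.* Let $Q$ be the closure of the component of the complement of the walls that contains $y$. It is convex. It is the union, over cells containing $y$, of their intersections with the closed Weyl chamber of $y$, so it has bounded diameter.

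Put $q=\pi_Q(z)$. Near $q$, the set $Q$ is defined by inequalities $f_{S_i}\le0$, where the $S_i\ni q$ are incident to $y$ and have linearly independent normals. The unit direction $\xi$ from $q$ to $z$ lies in the polar cone, so $\xi=\sum c_in_{S_i}$ with $c_i\ge0$. The $c_i$ are bounded because there are finitely many shapes. Thus $\xi\cdot n_{S_i}\ge1/C$ for some $i$. Convexity gives $f_{S_i}(z)\ge d(q,z)/C$. ∎

**Proposition 5.2.**

(a) *At most $C$ walls are adjacent to any $\sigma\in\mathcal C$.*

(b) *For each $R$ there is $D$ such that, if $\operatorname{def}_E(\sigma)\le R$ for all Coxeter flats $E$, then $\sigma$ is within distance $D$ of $X^{(0)}$.*

*Proof.* Let $y\in X^{(0)}$ be closest to $\sigma$. No wall incident to $y$ separates $y$ from $\sigma$. Let $W$ be a wall that is adjacent to $\sigma$ or separates $\sigma$ from $y$. No wall $S$ incident to $y$ separates $y$ from $W$. Indeed, such an $S$ would separate $\sigma$ from $W$ and give $y\in\sigma(S)\subset\sigma(W)$.

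*Claim. If $d(y,W)$ is large, then $W$ is a wall of a Coxeter flat $E$ such that no wall incident to $y$ separates $y$ from $P(E)$.*

Apply Lemma 5.1 to $y$ and $\pi_W(y)$. The resulting wall must cross $W$. Apply Proposition 4.3 at its intersection with $[y,\pi_W(y)]$. We obtain a Coxeter flat $E$ having $W$ as a wall, with $y_E$ far from $W$. By Proposition 4.4(b), any wall separating $y$ from $P(E)$ projects near $y_E$. It therefore misses $W$ and separates $y$ from $W$. This proves the claim.

By Lemma 2.3, every wall separating $y$ from $\pi_{P(E)}(y)$ is remote. So the claim and Lemma 5.1 give $d(y,P(E))\le C$. By Proposition 4.4(a), boundedly many $E$ occur. Each family contains at most two walls adjacent to $\sigma$, and boundedly many walls pass near $y$. This proves (a).

For (b), suppose that $W$ separates $y$ from $\sigma$ and that $d(y,W)$ is large compared with $R$. Take $E$ from the claim, choosing the parallel copy through $\pi_{P(E)}(y)$. Let $z\in E$ realize $\operatorname{def}_E(\sigma)$. Then $z$ is within $CR$ of $\sigma(W)$, so $d(y,z)$ is large.

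Let $S$ be given by Lemma 5.1 for $y,z$. By the claim, it meets $P(E)$. By Lemma 2.3, it separates $\pi_{P(E)}(y)$ from $z$, so it is a wall of $E$. Since $z$ is far from $S$, we have $z\in\sigma(S)$. Thus an incident wall separates $y$ from $\sigma$, a contradiction. All walls separating $y$ from $\sigma$ therefore pass near $y$, and their number is bounded. ∎

*Proof of Theorem C.* Part (a) bounds the valence. If there is no Coxeter flat, part (b) gives cocompactness.

If there is a Coxeter flat $E$, choose two consecutive walls in each family, with their halfspaces facing each other. These halfspaces pairwise intersect. By the Helly property of CAT(0) cube complexes, some $\sigma$ chooses them all. Hence $\operatorname{def}_E$ is unbounded, and so is the distance to $X^{(0)}$. ∎

## 6. The combing

Fix vertices $x,g$, and let $\mathcal S$ be the set of walls separating them. Write $U<V$ if $U$ separates $x$ from $V$. We identify down-sets of $\mathcal S$ with the elements of $\mathcal C$ between $x$ and $g$.

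Let $h(V)$ be the largest size of a chain ending at $V$. The *normal cube path* [NR1] is
$$\nu_n=\{V\in\mathcal S:h(V)\le n\}.$$
It can drift away from $X$. In type $\widetilde A_2$, it crosses one wall per step in each of the families $\alpha_1,\alpha_2,\alpha_1+\alpha_2$, whereas staying near $X$ requires two in the last. We will make the first two families wait.

### 6.1. The order near a Coxeter flat

For each $E$ choose a positive system $\Phi^+$ that is *compatible* with $(x,g)$, meaning
$$N_\alpha:=k_\alpha(g)-k_\alpha(x)\ge0\quad\text{for all }\alpha\in\Phi^+.$$
Any system for which $g_E-x_E$ is dominant will do. Index the walls of $\mathcal S$ in the family $\alpha$ by $1,\dots,N_\alpha$, starting from $x$. Let $h_E$ be the largest number of pairwise disjoint walls separating $x$ from $P(E)$.

**Lemma 6.1.** *There is an integer $b\ge1$, depending only on $X$, with the following properties. Let $V\in\mathcal S$ be a wall of $E$.*

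(a) *Every predecessor of $V$ lies in its family or separates $x$ from $P(E)$. If $V$ has index at least $b$, every wall separating $x$ from $P(E)$ precedes $V$.*

(b) *If $V<U\in\mathcal S$ and $U$ is not a wall of $E$, then $U$ succeeds all but the last $b$ walls of $\mathcal S$ in each family of $E$.*

*Proof.* A wall disjoint from $V$ lies in its family or is remote. A remote predecessor separates $x$ from $P(E)$, and a remote successor separates $g$ from $P(E)$. By Proposition 4.4(b), walls with these separation properties project near $x_E$ and $g_E$ respectively. The assertions follow because the halfspaces of the walls of $E$ are preimages under $\pi_E$. ∎

From index $b$ on, $h$ therefore increases by exactly one at each wall of a family. Writing $t_+=\max(t,0)$, we also have
$$k_\alpha(\nu_n)-k_\alpha(x)=\min\big(N_\alpha,(n-h_E)_+\big)+O(1).\tag{4}$$

### 6.2. Waiting in one flat

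Let $\alpha_i$ be the simple roots and $\theta$ the highest root. The *lag* of a positive root $\alpha=\sum m_i\alpha_i$ is
$$\lambda_\alpha=\sum_i m_ik_{\alpha_i}-k_\alpha.$$
Lags do not depend on the origin. They vanish for simple roots, and are $O(1)$ at vertices of $X$.

Fix a large constant $K$. Below, $O(1)$ is independent of $K$. Call the family $\alpha$, and each of its walls, *blocked* when
$$\lambda_\theta\ge K\quad\text{and}\quad\lambda_\alpha\le0.$$

Let $n_E\le\infty$ be the first time at which $\lambda_\theta(\nu_n)\ge K$. Define sets $\kappa_n^E\subset\mathcal S$ of walls of $E$ as follows. For $n\le n_E$, take the walls of $E$ in $\nu_n$. At each later step, add the next wall in every family that is unfinished and unblocked. Counters and lags make sense for $\kappa_n^E$. A wall of $E$ in $\nu_n\setminus\kappa_n^E$ is called *$E$-late* at time $n$.

To describe the resulting path, let $\omega_i$ be the basis dual to the $\alpha_i$. For $v=\sum a_i\omega_i$ with all $a_i\ge0$, put
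$$u_v(r)=\sum\min(r,a_i)\omega_i\qquad(r\ge0).$$
Let $\Psi(v,t)$ be the point of this path with norm $\min(\|v\|,t_+)$. The norm equals $\theta$ on dominant vectors, so it is additive along the path.

The definition of $\Psi$ is independent of the closed Weyl chamber containing $v$. Its domain is covered by finitely many closed polyhedral cones on which it is linear. Hence $\Psi$ is Lipschitz in $(v,t)$.

**Lemma 6.2.** *For sufficiently large $K$, we have $\kappa_n^E\subset\nu_n$, and the following hold.*

(a) *For all $\alpha$ and $n$,*
$$k_\alpha(\kappa_n^E)=\alpha\big(x_E+\Psi(g_E-x_E,n-h_E)\big)+O(K).$$

(b) *Suppose $V$ is $E$-late at time $n$. Then $n>n_E$, the index of $V$ exceeds one, $\lambda_\theta(\kappa_n^E)\ge K/2$, and $\nu_n\ne\mathcal S$. Moreover, if $U\in\mathcal S$ succeeds a wall of $E$ and is not itself one, then $h(U)>n+1$.*

*Proof.* First let $n\le n_E$, and put $r=(n-h_E)_+$. By (4),
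$$\lambda_\alpha=\sum m_i\min(r,N_{\alpha_i})-\min\Big(r,\sum m_iN_{\alpha_i}\Big)+O(1).$$
The main term vanishes at $m=0$ and is nondecreasing in each integer $m_i\ge0$. Since $\theta$ has the largest coefficients, both $\lambda_\alpha$ and $\mu_\alpha:=\lambda_\theta-\lambda_\alpha$ are at least $-O(1)$.

The formula also gives $n_E-h_E\ge K/C$. So at time $n_E$, every unfinished family has passed index $b$. From then on, $\nu_n$ advances every unfinished family at every step. Consequently $\kappa_n^E\subset\nu_n$, and a family can contain a late wall only after being blocked. The family $\theta$ is never blocked.

Three estimates control the later steps.

* *We have $\lambda_\theta\le K+O(1)$.* It increases by $O(1)$ per step. When it is at least $K$, all simple families are blocked, so it cannot increase.
* *We have $\lambda_\alpha\ge-O(1)$.* When $\lambda_\theta\ge K$, the lag $\lambda_\alpha$ can decrease only if it is positive, and only by one. When $\lambda_\theta<K$, it does not decrease unless all simple families in the support of $\alpha$ are finished. In that case it stays at least $\lambda_\alpha(g)$.
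* *The quantity $\mu_\alpha$ does not decrease when the family $\alpha$ advances.* This holds because $\theta-\alpha$ has nonnegative coefficients. After a step in which $\alpha$ is blocked, $\mu_\alpha\ge K-1$.

Thus $\lambda_\alpha\le K+O(1)$ while the family $\alpha$ is unfinished. Once it is finished, $\lambda_\alpha\le\lambda_\alpha(g)$. All lags are therefore $O(K)$.

Put $v=\sum N_{\alpha_i}\omega_i=g_E-x_E+O(1)$. After time $n_E$, the unfinished simple families advance together. With (4), this shows that the simple counters agree up to $O(1)$ with the values at $x_E+u_v(r_n)$, for some $r_n$. The bound on the lags extends this to all counters, up to $O(K)$. The $\theta$-counter still satisfies (4), so $u_v(r_n)=\Psi(v,n-h_E)+O(K)$. This proves (a).

If the family $\alpha$ contains a late wall, then it is unfinished and has been blocked. So $\mu_\alpha\ge K-1$, and $\lambda_\theta\ge K-O(1)$. Since
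$$\lambda_\theta\le\lambda_\theta(g)+k_\theta(g)-k_\theta,$$
at least $K-O(1)$ walls of the family $\theta$ remain. They all have height greater than $n$. Lemma 6.1(b) completes the proof of (b). ∎

### 6.3. Combining the flats

Let $\sigma_n$ be $\nu_n$ with all walls removed that are $E$-late at time $n$ for some $E$. These sets increase with $n$. By Lemma 6.2(b), they eventually equal $\mathcal S$.

**Lemma 6.3.** *For sufficiently large $K$:*

(a) *For each $E$ and $n$, either the walls of $E$ in $\sigma_n$ are exactly $\kappa_n^E$, or $n<n_E$ and $\nu_n$ contains at most $b$ walls of each family of $E$.*

(b) *Each $\sigma_n$ is a down-set. The set $\sigma_{n+1}\setminus\sigma_n$ consists exactly of the minimal elements of $\mathcal S\setminus\sigma_n$ that are not blocked at $\sigma_n$ in any Coxeter flat.*

*Proof.* (a) If the first alternative fails, some wall $V$ of $E$ is $E'$-late, with $E'\ne E$. Let $V'$ be the previous wall in its $E'$-family. By Proposition 4.4(a), $V'$ is not a wall of $E$. By Lemma 6.1(a), it precedes the walls of index $b$ and $b+1$ in any family of $E$ that has them.

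At least one of these two is not a wall of $E'$, again by Proposition 4.4(a). By Lemma 6.2(b), the wall of index $b+1$ has height greater than $n$. So $\nu_n$ contains at most $b$ walls of each family of $E$. The lags in $E$ are then $O(1)$ up to time $n$, so $n<n_E$.

(b) Assume inductively that $\sigma_n$ is a down-set. By (a), a family of $E$ is blocked at $\sigma_n$ only if $n\ge n_E$. For such $n$, the sets $\sigma_n$ and $\kappa_n^E$ contain the same walls of $E$. Hence no blocked wall is added.

Let $V\in\sigma_{n+1}$ and $U<V$. Then $h(U)\le n$. If $U\notin\sigma_n$, it is $E$-late for some $E$. Since $h(V)\le n+1$, Lemma 6.2(b) makes $V$ a wall of $E$, necessarily in the family of $U$. But $U\notin\kappa_n^E$ implies $V\notin\kappa_{n+1}^E$, a contradiction. So only minimal walls are added.

Conversely, suppose $V$ is minimal in $\mathcal S\setminus\sigma_n$ and is not added. Then $h(V)\le n+1$, so $V$ is $E$-late at time $n+1$ for some $E$. Thus $n\ge n_E$. By (a), $V$ is the next wall of its family after $\kappa_n^E$. So this family is blocked at $\sigma_n$. ∎

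Call the sequence $(\sigma_n)$, stopped on reaching $g$, a *run*. We allow every choice of compatible positive systems, so the set of runs is $G$-invariant. By Lemma 6.3(b), a stationary step would repeat forever. So each step crosses a wall, and a run has length at most $|\mathcal S|$.

Say that $E$ is *visible* from $\sigma$ if no wall separates $\sigma$ from $P(E)$. If some wall $U$ does separate them, then $\sigma(U)$ has bounded projection to $E$. For every wall of $E$ missing this projection, $\sigma$ chooses the side containing it. So all lags in $E$ are $O(1)$.

Now fix $K$ large enough for the preceding lemmas, and so large that $\lambda_\theta\ge K/2$ implies visibility. Any flat that blocks a wall or has a late wall at time $n$ is then visible from $\sigma_n$.

**Proposition 6.4.** *There is $C$ such that:*

(a) *every $\sigma_n$ is within distance $C$ of $X^{(0)}$, and at most $C$ flats are visible from it;*

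(b) *two runs whose corresponding endpoints are equal or joined by an edge of $X$ are within distance $C$ at all times. Here runs are extended constantly after they end.*

*Proof.* By Lemma 6.3(a), the formula of Lemma 6.2(a) also holds for the counters of $\sigma_n$. So all its defects are bounded, and Proposition 5.2(b) gives a nearby vertex $y$.

If $E$ is visible from $\sigma_n$, boundedly many walls separate $y$ from $P(E)$. Lemma 2.3 and (1) then bound $d(y,P(E))$. Proposition 4.4(a) gives (a).

For (b), use primes for the second run. Apart from at most two walls, $\mathcal S$ and $\mathcal S'$ agree, with the same orientations, and the heights $h,h'$ differ by at most one. Each level of $h$ is an antichain, so it has bounded size by Lemma 2.4. Thus $\nu_n$ and $\nu'_n$ are uniformly close.

Any other wall separating $\sigma_n$ from $\sigma'_n$ is late in one of the runs. It therefore belongs to one of boundedly many visible flats. In each such flat, the data $x_E,g_E,h_E$ of the two runs differ by at most one. Since $\Psi$ is Lipschitz, their counters differ by a bounded amount. ∎

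## 7. Regularity and the proof of Theorem A

The *state* of a run at time $n$ consists of:

* the element $\sigma_n$;
* the set of adjacent walls separating $\sigma_n$ from $x$, called the *backward set*;
* the set of adjacent walls separating $\sigma_n$ from $g$, called the *forward set*;
* the chosen positive systems of the flats visible from $\sigma_n$.

The forward set is the set of minimal elements of $\mathcal S\setminus\sigma_n$. So the state determines $\sigma_{n+1}$, by Lemma 6.3(b). By Propositions 5.2(a) and 6.4(a), $G$ acts on the states with finitely many orbits and finite stabilizers, and each state has finitely many possible successors.

**Lemma 7.1.** *Suppose a run from $x$ to $g$ and a run from $x'$ to $g'$ pass through the same state. Following the first up to this state and the second afterwards gives the state sequence of a run from $x$ to $g'$.*

*Proof.* Let $\sigma$ be the common element. If some wall separated $\sigma$ from both $x$ and $g'$, then one with minimal halfspace $\sigma(V)$ would be adjacent to $\sigma$. It would lie in both the backward and the forward set, which is impossible. So the spliced path crosses each wall at most once.

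Let $\rho$ lie on the first part, and let $V$ be adjacent to $\rho$. If $V$ separates $\sigma$ from $g$, then $V$ is adjacent to $\sigma$. Indeed, a wall separating $\sigma$ from $V$ would separate $\sigma$ from $g$. It would not have been crossed between $\rho$ and $\sigma$, so it would separate $\rho$ from $V$.

Thus $V$ separates $\rho$ from $g$ exactly when it separates $\rho$ from $\sigma$ or lies in the forward set at $\sigma$. The same argument applies to $g'$. Hence splicing changes no forward set. By symmetry, it changes no backward set.

Since no wall is crossed twice, the times at which a flat $E$ is visible form an interval. The recorded positive systems for $E$ are therefore all equal.

Compatibility can be read from any state at which $E$ is visible. At such a state $\rho$, the two walls $\{\alpha=k_\alpha(\rho)\pm\frac12\}$ are adjacent to $\rho$, since any wall disjoint from one of them is remote or in the same family. Compatibility says that, for each positive $\alpha$, the upper wall is not in the backward set and the lower wall is not in the forward set. So the recorded systems are compatible with $(x,g')$.

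Choose arbitrary compatible systems for the flats that are never visible. The spliced path obeys the rule of Lemma 6.3(b), so it is the run for these choices. ∎

*Proof of Theorem A.* We use the standard criterion that a group is biautomatic if it has a regular language mapping onto it finite-to-one and satisfying the two-sided synchronous fellow traveller property [E+, §2.5; Am].

Form a directed graph on the states by joining states that are consecutive in some run. Call a state *initial* if its backward set is empty, and *final* if its forward set is empty. By Lemma 7.1 and induction, the paths from initial to final states are exactly the state sequences of runs.

Fix a vertex $x_0$ and orbit representatives $s_1,\dots,s_r$ for the states. Define a nondeterministic automaton on the $s_i$, together with a start node and an accept node. It has a transition labelled $a\in G$:

* from the start to $s_i$, if $as_i$ is an initial state at $x_0$;
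* from $s_i$ to $s_j$, if $(s_i,as_j)$ is an edge;
* from $s_i$ to the accept node, if $s_i$ is a final state at $ax_0$.

Only finitely many labels occur, so the accepted language $L$ is regular.

An accepting path labelled $a_0\cdots a_{N+1}$ gives a run from $x_0$ to $a_0\cdots a_{N+1}x_0$, with states $a_0\cdots a_ns_{i_n}$. Conversely, for $\gamma\in G$, every run from $x_0$ to $\gamma x_0$ gives an accepted word representing $\gamma$. So $L$ maps onto $G$. The map is finite-to-one because runs with given endpoints have bounded length.

Finally, the point $a_0\cdots a_nx_0$ is uniformly close to the $n$th element of the corresponding run. The orbit map is a quasi-isometry from $G$ to $X^{(0)}$, and translates of runs are runs. Proposition 6.4(b), applied a bounded number of times, gives the two-sided synchronous fellow traveller property. Hence $G$ is biautomatic. ∎
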